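\documentclass[reqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\bigskip}

\begin{document}

\title{Subgraphs of jumbled graphs: singular values and the sharp counting lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a graph of order $n$ such that
\[
\bigl|e(X,Y)-p|X||Y|\bigr|\leq\beta\sqrt{|X||Y|}
\]
for all vertex sets $X,Y$. We show that, for every $t\geq4$, the counting lemma and the removal lemma for $K_t$ hold for the subgraphs of $\Gamma$ whenever
\[
\beta\leq cp^{t-1}n
\]
with $c>0$ sufficiently small, and that this condition is optimal apart from the value of $c$. The best condition known before, due to Conlon, Fox and Zhao, was $\beta\leq cp^{t}n$. More generally, $\beta\leq cp^{\Delta}n$ suffices for the counting, removal, stability and Ramsey theorems for every graph of maximum degree $\Delta\geq3$.

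\textbf{Keywords: }\textit{discrepancy, singular values, jumbled graphs, counting lemma, removal lemma}
\end{abstract}

\section{Introduction}

We write $\sigma_1(Z)\geq\sigma_2(Z)\geq\dots$ for the singular values of a real matrix $Z$, and $\|Z\|_r=(\sum_i\sigma_i(Z)^r)^{1/r}$ for its Schatten norms. For vertex sets $X,Y$ of a graph $G$, we let $e_G(X,Y)$ count the adjacent pairs in $X\times Y$. The neighborhood of a vertex $u$ is $N(u)$, and an \emph{embedding} is an injective homomorphism.

Let $0<p\leq1$. In a variant of Thomason's terminology \cite{Tho}, a graph $\Gamma$ of order $n$ is \emph{$(p,\beta)$-jumbled} if
\[
\bigl|e_\Gamma(X,Y)-p|X||Y|\bigr|\leq\beta\sqrt{|X||Y|}
\]
for all $X,Y\subset V(\Gamma)$. When $p$ is the density of $\Gamma$, the least such $\beta$ is the discrepancy $disc_2(\Gamma)$ studied by Bollob\'as and Nikiforov \cite{BN}. For a $pn$-regular graph one may take $\beta$ to be the second singular value of the adjacency matrix. The converse holds only up to a logarithmic factor \cite{BN,BL}, so a bound on the discrepancy is the weaker hypothesis.

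In a dense graph, small discrepancy determines the number of copies of every fixed graph \cite{CGW}. In a sparse graph, an edge distribution that is uniform up to $o(pn^2)$ controls neither these numbers nor the second singular value (see \cite{CG,KS} and \cite[Section 4]{BN}). A stronger hypothesis does work: if $H$ has maximum degree $\Delta$ and
\begin{equation}
\beta=o(p^{\Delta}n),\label{host}
\end{equation}
then $\Gamma$ has $(1+o(1))p^{e(H)}n^{|H|}$ labelled copies of $H$. In spectral form this is a theorem of Alon (see \cite{KS}); for jumbled graphs see \cite{CFZ}.

Extremal problems require more. There one is given an arbitrary subgraph $G$ of $\Gamma$, and the sparse regularity lemma describes its edge distribution only up to $o(pn^2)$. A \emph{counting lemma} asserts that this coarse description determines the number of copies of $H$ in $G$. Its best known consequence is the \emph{removal lemma}: if $G$ has $o(p^{e(H)}n^{|H|})$ copies of $H$, then all of them can be destroyed by deleting $o(pn^2)$ edges.

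\begin{problem}\label{prob}
What is the least $k$ such that $\beta=o(p^kn)$ implies the counting lemma and the removal lemma for $K_t$ in the subgraphs of a $(p,\beta)$-jumbled graph?
\end{problem}

Kohayakawa, R\"odl, Schacht and Skokan \cite{KRSS} proved that $k=3$ suffices for triangles. Conlon, Fox and Zhao \cite{CFZ} obtained counting lemmas for all graphs, with $k=t$ for $K_t$ and $k=\Delta+1$ for graphs of maximum degree $\Delta$. Allen, B\"ottcher, Skokan and Stein \cite{ABSS} improved the exponent for some graphs, but not for cliques; see also the survey \cite{Con}. The exponent $t-1$ was known to suffice for Tur\'an's theorem, by a direct argument of Sudakov, Szab\'o and Vu \cite{SSV}. In the other direction, $K_t$-free graphs with $\beta=O(p^{t-1}n)$ are known for $t=3$ \cite{Alon} and $t=4$ \cite{HIV}. For general $t$ the graphs of \cite{BIP} have $\beta=O(p^{t/2}n)$.

The aim of this paper is to solve Problem \ref{prob} for every $t\geq4$. The answer is
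\[
k=t-1.
\]
In Section \ref{sec3} we prove the counting lemma for every graph of maximum degree at most $\Delta$, where $\Delta\geq3$, under the same condition (\ref{host}) that is used for counting in $\Gamma$ itself. In Section \ref{sectight} we check that the classical elliptic polar graphs rule out any weaker condition for $K_{\Delta+1}$. For triangles we recover the exponent $3$ of \cite{KRSS} and do not improve it. For graphs whose degeneracy is much smaller than their maximum degree, the lemmas of \cite{CFZ,ABSS} can be stronger than ours.

The main new tool, given in Section \ref{sec2}, is an inequality for singular values. Each passage to the neighborhood of a vertex may lower the exponent of $\Gamma$ by one. Starting from $t-1$, we thus arrive at a triangle problem with exponent $2$, to which the known counting lemma does not apply. We therefore keep track of the sum of the cubes of the singular values of the error matrix, instead of its discrepancy. This sum controls triangle counts with no further hypothesis, and we show that it stays small in neighborhoods.

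In Section \ref{sec4} we deduce the removal, stability and Ramsey theorems.

\section{Singular values of dominated matrices}\label{sec2}

Let $V$ be a finite set. A \emph{weight} is a positive function on $V$, regarded as a measure, and a \emph{kernel} is a real function on $V\times V$. Given weights $\mu,\nu$, a kernel $g$ defines an operator from $L^2(\nu)$ to $L^2(\mu)$. Its singular values are those of the matrix $(\sqrt{\mu(a)}\,g(a,c)\sqrt{\nu(c)})$. We write $\sigma_1(g;\mu,\nu)$ and $\|g\|_{r;\mu,\nu}$ for the corresponding norms, and set
\[
\|g\|_{\square;\mu,\nu}=\max_{|f|,|f'|\leq1}\Bigl|\iint f(a)g(a,c)f'(c)\,d\mu(a)\,d\nu(c)\Bigr|.
\]
The weights are omitted when they are clear. Note that $\|g\|_2^2=\iint g^2$, and that
\begin{equation}
\sigma_1(g;\mu',\nu')\leq\sqrt{ss'}\,\sigma_1(g;\mu,\nu)\quad\text{if }\mu'\leq s\mu,\ \nu'\leq s'\nu.\label{restr}
\end{equation}

Throughout this section $A$ is a symmetric kernel, $g$ is a kernel, and
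\[
0<A\leq1/p,\qquad B=A-1,\qquad|g|\leq A,
\]
where all three relations are entrywise. We often write $A_{ac}$ for $A(a,c)$. The weights $\mu,\nu,\xi$ have total mass at most $M$, and $C$ denotes constants depending only on $M$. We call a pair $(\mu,\nu)$ \emph{$\eta$-mixing} if $\sigma_1(B;\mu,\nu)\leq\eta$.

Let $(\mu,\nu)$ be $\eta$-mixing with $\eta\leq1$, and set
\[
d_\nu(a)=\int A_{ac}\,d\nu(c),\quad N_\nu(a,b)=\int A_{ac}A_{bc}\,d\nu(c),\quad L(a,b)=\int g_{ac}g_{bc}\,d\nu(c).
\]
Since $\sigma_1(A)\leq M+1$ and $g^2\leq A^2\leq A/p$ entrywise, we have
\begin{equation}
\int d_\nu^2\,d\mu\leq C,\qquad\|g\|_2^2\leq\|A\|_2^2\leq\frac Cp,\qquad\int L(a,a)^2\,d\mu(a)\leq\frac C{p^2}.\label{basic}
\end{equation}
Also $N_\nu(a,b)-\nu(V)=\int(B_{ac}A_{bc}+B_{bc})\,d\nu(c)$, so the inequality $\|YZ\|_2\leq\sigma_1(Y)\|Z\|_2$ gives
\begin{equation}
\|N_\nu-\nu(V)\|_{2;\mu,\mu}\leq C\eta p^{-1/2}.\label{codeg}
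\end{equation}
Finally, a positive semidefinite kernel $K$ is a sum of kernels $f(a)f(b)$, and therefore
\begin{equation}
\iiint K(a,b)B_{ac}B_{bc}\,d\mu(a)\,d\mu(b)\,d\nu(c)\leq\eta^2\int K(a,a)\,d\mu(a).\label{psd}
\end{equation}

\subsection{An upper bound on $\|g\|_3$}

We first show that for a dominated kernel small discrepancy implies small singular values. A statement like the first inequality below is part of the relative quasi-randomness theory of \cite{CFZ}. The second is a matrix version of the Tomas--Stein argument \cite{Tom}.

\begin{lemma}\label{lcut}
If $g$ is symmetric and $(\mu,\mu)$ is $\eta$-mixing with $\eta\leq1$, then
\[
\sigma_1(g)\leq C\bigl(\|g\|_\square^{1/3}+\eta\bigr)\qquad\text{and}\qquad\|g\|_3^3\leq C\bigl(\sigma_1(g)+\sqrt\eta/p\bigr).
\]
\end{lemma}

\begin{proof}
Assume $g\neq0$. Split a unit vector $u$ as $u'+u''$, where $u'$ retains the entries of modulus at most $s$. Then $\int|u''|\,d\mu\leq1/s$, and so
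\[
|\langle u,gu\rangle|\leq|\langle u',gu'\rangle|+2\langle|u''|,A|u|\rangle\leq s^2\|g\|_\square+2\sqrt M/s+2\eta.
\]
Taking $s=\|g\|_\square^{-1/3}$ gives the first inequality.

Let $g(a,b)=\sum_i\lambda_iu_i(a)u_i(b)$ with $u_i$ orthonormal, and put $K(a,b)=\sum_i\lambda_i|\lambda_i|u_i(a)u_i(b)$. By the Cauchy--Schwarz inequality,
\[
\|g\|_3^6=\Bigl(\iint gK\Bigr)^2\leq C\iint AK^2=C\sum_i\lambda_i^4+C\iint BK^2,
\]
where the products are entrywise. We have $\sum_i\lambda_i^4\leq\sigma_1(g)\|g\|_3^3$, while by (\ref{basic})
\[
\iint BK^2\leq\sum_{i,j}\lambda_i^2\lambda_j^2\,|\langle u_iu_j,B(u_iu_j)\rangle|\leq\eta\int L(a,a)^2\,d\mu(a)\leq\frac{C\eta}{p^2}.
\]
Solving the resulting quadratic inequality for $\|g\|_3^3$ completes the proof.
\end{proof}

\subsection{Restriction to a neighborhood}

For $x\in V$ define the weight $\mu_x(a)=A_{xa}\mu(a)$. If $A$ is thought of as an adjacency matrix divided by $p$, then $\mu_x$ is the rescaled restriction of $\mu$ to the neighborhood of $x$. By (\ref{restr}), such a restriction can multiply singular values by as much as $1/p$. On average, however, the sum of their cubes behaves much better.

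\begin{theorem}\label{thkey}
Let $0<\eta\leq p^2$, and let the pairs $(\xi,\mu)$, $(\xi,\nu)$ and $(\mu,\nu)$ be $\eta$-mixing. Then
\[
\int\|g\|_{3;\mu_x,\nu_x}^3\,d\xi(x)\leq C\Bigl(\|g\|_{3;\mu,\nu}^3+\frac\eta{p^2}\Bigr).
\]
\end{theorem}

In the rest of this section $a$ and $b$ are integrated against $\mu$, $c$ against $\nu$, and $x$ against $\xi$, unless stated otherwise. We need one technical lemma.

\begin{lemma}\label{ltech}
Under the hypotheses of Theorem \ref{thkey},
\begin{equation}
\int_{a,c,x}A_{ac}A_{xa}(A_{xc}+1)\leq C,\label{tri}
\end{equation}
and the kernel $\Psi(a,b)=\int_{c,x}g_{ac}g_{bc}A_{xa}A_{xb}B_{xc}$ satisfies $\|\Psi\|_{2;\mu,\mu}\leq C\eta p^{-3/2}$.
\end{lemma}

\begin{proof}
Write $A_{xc}+1=2+B_{xc}$. The first term contributes $2\int d_\nu d_\xi\,d\mu\leq C$ to (\ref{tri}). Fixing $a$ and using that $(\xi,\nu)$ is $\eta$-mixing, we see that the second contributes at most $\eta\|A\|_{2;\mu,\nu}\|A\|_{2;\mu,\xi}\leq C\eta/p$. This proves (\ref{tri}).

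Now set
\[
D(a,b,c)=\int_xA_{xa}A_{xb}B_{xc},\qquad Q(a,b)=\int_cA_{ac}A_{bc}D(a,b,c)^2.
\]
By the Cauchy--Schwarz inequality, $\Psi^2\leq N_\nu Q$ entrywise. We estimate $Q$ in two ways. First,
\[
Q(a,b)\leq p^{-2}\int_cD^2\leq\eta^2p^{-2}\int_xA_{xa}^2A_{xb}^2\leq\eta^2p^{-4}N_\xi(a,b),
\]
so $\|Q\|_2\leq C\eta^2p^{-4}$ by (\ref{codeg}).

Second, writing $A_{xb}=1+B_{xb}$, split $D=D_0+D_1$. The function $D_0(a,c)=\int_xA_{xa}B_{xc}$ has $\|D_0\|_2\leq C\eta p^{-1/2}$, and hence
\[
\int_{a,b,c}A_{ac}A_{bc}D_0^2\leq Mp^{-2}\|D_0\|_2^2\leq C\eta^2p^{-3}.
\]
For fixed $a$ and $c$, the function $D_1(a,\cdot,c)$ is the image under $B$ of $x\mapsto A_{xa}B_{xc}$. Since $B_{xc}^2\leq(A_{xc}+1)/p$, we get
\[
\int_bA_{bc}D_1^2\leq\frac{\eta^2}p\int_xA_{xa}^2B_{xc}^2\leq\frac{\eta^2}{p^3}\int_xA_{xa}(A_{xc}+1).
\]
Multiply by $A_{ac}$, integrate, and apply (\ref{tri}). Altogether, $\iint Q\leq C\eta^2p^{-3}$. Therefore, by (\ref{codeg}),
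\[
\|\Psi\|_2^2\leq M\iint Q+\|N_\nu-\nu(V)\|_2\|Q\|_2\leq C\eta^2p^{-3}+C\eta^3p^{-9/2}\leq C\eta^2p^{-3},
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thkey}]
Let $g(a,c)=\sum_i\sigma_iu_i(a)v_i(c)$ be a singular value decomposition with respect to $(\mu,\nu)$. Let $g_0$ be the sum of the terms with $\sigma_i\leq\eta$, and define the positive semidefinite kernels
\[
P(a,b)=\sum_{\sigma_i>\eta}\sigma_iu_i(a)u_i(b),\qquad P'(c,c')=\sum_{\sigma_i>\eta}\sigma_iv_i(c)v_i(c').
\]
As $L(a,b)=\sum_i\sigma_i^2u_i(a)u_i(b)$, we have
\begin{equation}
P(a,a)\leq\frac{L(a,a)}\eta,\qquad\int_{a,b}P(a,b)L(a,b)\leq\|g\|_3^3,\qquad\|P\|_2\leq\frac C{\sqrt p}.\label{P}
\end{equation}

Fix $x$, and let $g(a,c)=\sum_ks_k\phi_k(a)\psi_k(c)$ be a singular value decomposition with respect to $(\mu_x,\nu_x)$. By (\ref{restr}), $\sigma_1(g_0;\mu_x,\nu_x)\leq\eta/p$. Hence
\begin{align*}
s_k&\leq\frac\eta p+\sum_{\sigma_i>\eta}\sigma_i\Bigl(\int u_i\phi_k\,d\mu_x\Bigr)\Bigl(\int v_i\psi_k\,d\nu_x\Bigr)\\
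&\leq\frac\eta p+\frac12\iint P(a,b)\phi_k(a)\phi_k(b)\,d\mu_x\,d\mu_x+\frac12\iint P'(c,c')\psi_k(c)\psi_k(c')\,d\nu_x\,d\nu_x.
\end{align*}
Multiply by $s_k^2$ and sum over $k$, noting that $\sum_ks_k^2\phi_k(a)\phi_k(b)=\int_cg_{ac}g_{bc}A_{xc}$. Integrating over $x$, we obtain
\begin{equation}
\int_x\|g\|_{3;\mu_x,\nu_x}^3\leq\frac\eta p\int_{a,c,x}g_{ac}^2A_{xa}A_{xc}+\frac{I+I'}2,\label{split}
\end{equation}
where
\[
I=\int_{a,b,c,x}P(a,b)\,g_{ac}g_{bc}A_{xa}A_{xb}A_{xc},
\]
and $I'$ is the same expression for the transpose of $g$, with $\mu$ and $\nu$ interchanged. By (\ref{tri}), the first term on the right of (\ref{split}) is at most $C\eta/p^2$. By symmetry it remains to bound $I$.

Writing $A_{xc}=1+B_{xc}$, we find that
\[
I=\int_{a,b,x}K(a,b)A_{xa}A_{xb}+\int_{a,b}P(a,b)\Psi(a,b),\qquad K(a,b)=P(a,b)L(a,b).
\]
By (\ref{P}) and Lemma \ref{ltech}, the second term is at most $\|P\|_2\|\Psi\|_2\leq C\eta/p^2$. The kernel $K$ is positive semidefinite by Schur's product theorem. Hence, using $A=1+B$ and then (\ref{psd}), (\ref{P}) and (\ref{basic}), the first term is at most
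\begin{align*}
2M\int_{a,b}K(a,b)+2\int_{a,b,x}K(a,b)B_{xa}B_{xb}&\leq2M\|g\|_3^3+2\eta^2\int_a\frac{L(a,a)^2}\eta\\
&\leq2M\|g\|_3^3+\frac{C\eta}{p^2}.
\end{align*}
The theorem follows.
\end{proof}

When only one side is restricted, less mixing is needed and the proof is simpler. Part (iii) below is close to the one-sided inheritance argument of \cite{ABSS}.

\begin{lemma}\label{lone}
Let $(\mu,\nu)$ be $1$-mixing and $(\xi,\mu)$ be $\eta$-mixing, where $\eta\leq p^{1/2}$. Then

\emph{(i)} $\int_x\|g\|_{3;\mu_x,\nu}^3\leq C(\|g\|_{3;\mu,\nu}^3+\eta p^{-3/2})$;

\emph{(ii)} $\int_x\|g\|_{4;\mu_x,\nu}^4\leq C(\|g\|_{4;\mu,\nu}^4+\eta^2p^{-2})$;

\emph{(iii)} $\int_x\|g\|_{\square;\mu_x,\nu}^2\leq C\|g\|_{4;\mu,\nu}^2$.
\end{lemma}

\begin{proof}
Replacing $\mu$ by $\mu_x$ adds the kernel $Z_x(c,c')=\int_ag_{ac}g_{ac'}B_{xa}$ to the operator $g^*g$ on $L^2(\nu)$. Thus, for $r=3,4$,
\[
\|g\|_{r;\mu_x,\nu}^r\leq2\|g\|_{r;\mu,\nu}^r+2\|Z_x\|_{r/2}^{r/2}.
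\]
By Schur's theorem, (\ref{psd}) and (\ref{basic}),
\[
\int_x\|Z_x\|_2^2=\int_{a,b,x}L(a,b)^2B_{xa}B_{xb}\leq C\eta^2p^{-2},
\]
which gives (ii). Also
\[
\int_x\|Z_x\|_1\leq\int_{a,x}(A_{xa}+1)L(a,a)\leq\frac1p\int(d_\xi+M)d_\nu\,d\mu\leq\frac Cp.
\]
Since $\|Z\|_{3/2}^{3/2}\leq\|Z\|_1^{1/2}\|Z\|_2$, part (i) follows by the Cauchy--Schwarz inequality. Finally, the same inequality in the variable $c$ gives
\[
\|g\|_{\square;\mu_x,\nu}^2\leq M\int_{a,b}|L(a,b)|A_{xa}A_{xb}.
\]
The integral of the right-hand side over $x$ is at most $M\|L\|_2\|N_\xi\|_2$. Here $\|L\|_2=\|g\|_4^2$, and $\|N_\xi\|_2\leq C$ by (\ref{codeg}).
\end{proof}

\section{A counting lemma for graphs of bounded degree}\label{sec3}

Let $G$ be a graph on a set $V$ of size $n$. With $p$ given, call a symmetric kernel $W:V\times V\to[0,1]$ an \emph{$\varepsilon$-model} of $G$ if
\[
\Bigl|e_G(X,Y)-p\sum_{x\in X}\sum_{y\in Y}W(x,y)\Bigr|\leq\varepsilon pn^2\quad\text{for all }X,Y\subset V.
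\]
In this section we prove our main theorem and show that its hypothesis on $\beta$ is tight.

\begin{theorem}\label{thmain}
Let $\Delta\geq3$, and let $H$ be a graph on $\{1,\dots,h\}$ of maximum degree at most $\Delta$. There is a constant $C=C(h,\Delta)$ with the following property. Let $0<\varepsilon\leq1/16$, and let $\Gamma$ be a $(p,\beta)$-jumbled graph of order $n$ with
\[
\beta\leq\varepsilon p^{\Delta}n.
\]
Let $G$ be a spanning subgraph of $\Gamma$ with an $\varepsilon$-model $W$, and let $X_1,\dots,X_h\subset V(\Gamma)$. Then the number $\mathcal N$ of embeddings of $H$ in $G$ that map each $i$ into $X_i$ satisfies
\[
\Bigl|\mathcal N-p^{e(H)}\sum_{x_1\in X_1,\dots,x_h\in X_h}\ \prod_{ij\in E(H)}W(x_i,x_j)\Bigr|\leq C\varepsilon^{1/12}p^{e(H)}n^h.
\]
\end{theorem}

We keep the notation $A$, $B$ of Section \ref{sec2}. In what follows $\omega$ is a weight with $\omega(V)\leq1$, $0<\gamma\leq1$, and $F$ is a graph of order at most $h$ and maximum degree at most $\Delta$. Constants now depend only on $h$ and $\Delta$.

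\subsection{Counting in the host}

For $R\subset V(F)$, a tuple $\mathbf x\in V^R$ and $S\subset R$, set
\[
\pi_R(\mathbf x)=\prod_{i\in R}\omega(x_i)\prod_{ij\in E(F[R])}A(x_i,x_j),\qquad\omega_S(a)=\omega(a)\prod_{i\in S}A(x_i,a),
\]
and let $\pi=\pi_{V(F)}$. The weight $\omega_S$ represents the common neighborhood of the points $x_i$, $i\in S$. Call $\mathbf x$ \emph{good} if $\omega_S(V)\leq\Delta+1$ for every $S\subset R$ with $|S|\leq\Delta$. A restriction of a good tuple is good. Part (i) of the next lemma is the usual argument for counting in a jumbled graph (see \cite{CFZ}).

\begin{lemma}\label{lhost}
\emph{(i)} Suppose that for all $\phi,\psi:V\to[0,1]$,
\begin{equation}
\Bigl|\iint\phi(a)B_{ab}\psi(b)\,d\omega\,d\omega\Bigr|\leq\gamma p^{\Delta-1}\Bigl(\int\phi\,d\omega\int\psi\,d\omega\Bigr)^{1/2}.\label{J}
\end{equation}
Then $\pi$ has total mass at most $2^{e(F)}$. Moreover, every event $\mathcal E$ that depends only on the coordinates in a set $S$ satisfies $\pi(\mathcal E)\leq\pi_S(\mathcal E)+C\gamma$.

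\emph{(ii)} If $(\omega,\omega)$ is $\gamma p^{\Delta-1}$-mixing, then the tuples that are not good have $\pi$-measure at most $C\gamma$.
\end{lemma}

\begin{proof}
(i) Let $ij$ be an edge with $i\notin S$. In the integral defining $\pi(\mathcal E)$, fix all variables other than $x_i,x_j$. The part of the integrand that remains has the form $\phi(x_i)A(x_i,x_j)\psi(x_j)$ with $0\leq\phi,\psi\leq p^{1-\Delta}$, where the indicator of $\mathcal E$ is included in $\psi$. By (\ref{J}), replacing $A(x_i,x_j)$ by $1$ changes its integral by at most $\gamma(\int\phi\,d\omega+\int\psi\,d\omega)/2$. So deleting $ij$ changes $\pi(\mathcal E)$ by at most $\gamma$ times the average of the total masses for $F-i$ and $F-j$.

Taking $S=\varnothing$, we get the first assertion by induction on $e(F)$. Deleting all edges not inside $S$ then gives the second.

(ii) The hypothesis implies (\ref{J}). Since $\omega_\varnothing(V)\leq1$, for every tuple that is not good there are a set $S$ with $|S|\leq\Delta-1$ and a vertex $j\notin S$ such that
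\[
\omega_S(V)\leq\Delta\qquad\text{and}\qquad\omega_{S\cup\{j\}}(V)-\omega_S(V)>1.
\]
Fix $S$ and $j$, and call this event $\mathcal E$. The last difference equals $(B\phi)(x_j)$, where $\phi=\prod_{i\in S}A(x_i,\cdot)$, and on $\mathcal E$ we have $\int\phi^2\,d\omega\leq\Delta p^{1-\Delta}$. By Chebyshev's inequality, the points $x_j$ at which $B\phi>1$ have $\omega$-measure at most $\Delta\gamma^2p^{\Delta-1}$. The edges from $j$ to $S$ contribute a factor at most $p^{1-\Delta}$. Thus $\pi_{S\cup\{j\}}(\mathcal E)\leq C\gamma^2$, and (i) completes the proof.
\end{proof}

\subsection{The choice of an edge}

Let $uvw$ be a triangle of $F$. For its edge $uv$ set
\[
S=N(u)\setminus\{v,w\},\qquad T=N(v)\setminus\{u,w\},
\]
so that $|S|,|T|\leq\Delta-2$. Given an ordering of $S\cup T$ and $y\in S\cup T$, let $s(y)$, $t(y)$ and $k(y)$ be the numbers of predecessors of $y$ in $S$, $T$ and $N(y)$, respectively. Call the ordering \emph{admissible} if

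\emph{(a)} $s(y)+k(y)\leq2\Delta-6$ and $t(y)+k(y)\leq2\Delta-6$ for $y\in S\cap T$;

\emph{(b)} $s(y)+k(y)\leq2\Delta-5$ for $y\in S\setminus T$;

\emph{(c)} $t(y)+k(y)\leq2\Delta-5$ for $y\in T\setminus S$.

\noindent In a clique every ordering is admissible. In general we have the following.

\begin{lemma}\label{lorder}
If $F$ has an edge, then it has either an edge that lies in no triangle, or a triangle all three of whose edges have admissible orderings.
\end{lemma}

\begin{proof}
In the notation above put $U=S\cup T\cup\{u,v\}$. Call the edge $uv$ of the triangle \emph{closed} if $S\cup T\neq\varnothing$ and every vertex of $S\cup T$ has $\Delta$ neighbors in $U$. We first show that an edge that is not closed has an admissible ordering. We may assume that some $z\in S\cup T$ has at most $\Delta-1$ neighbors in $U$.

If $z\in S\cap T$, put $z$ last. Then $s(z),t(z),k(z)\leq\Delta-3$. Any other vertex $y$ has $s(y)\leq\Delta-4$ if $y\in S$, and $t(y)\leq\Delta-4$ if $y\in T$. Also $k(y)\leq\Delta-1$, and $k(y)\leq\Delta-2$ if $y\in S\cap T$. So the ordering is admissible.

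Otherwise, by symmetry, $z\in T\setminus S$. List $S$ first and put $z$ last. For $y\in S$ we have $k(y),t(y)\leq s(y)\leq\Delta-3$. For $y\in T\setminus S$ other than $z$ we have $t(y)\leq\Delta-4$ and $k(y)\leq\Delta-1$. Finally, $t(z)\leq\Delta-3$ and $k(z)\leq\Delta-2$. Again the ordering is admissible.

Suppose now that every edge lies in a triangle and every triangle has a closed edge. Choose a triangle $uvw$ and a closed edge $uv$ with $|U|$ minimal. The only edges leaving $U$ are $uw$ and $vw$. Take a triangle through a vertex of $S\cup T$. It lies in $U$; name it $u'v'w'$ so that $u'v'$ is closed. The corresponding set $U'$ is contained in $(U\cup\{w\})\setminus\{w'\}$. Since $w$ has only $2<\Delta$ neighbors in $U$, we have $w\notin U'$. Thus $|U'|<|U|$, a contradiction.
\end{proof}

\begin{proposition}\label{pedge}
Let $(\omega,\omega)$ be $\gamma p^{\Delta-1}$-mixing, and let $e(F)\geq1$. Then $F$ has an edge $e$ with the following property. Suppose that $|f_i|\leq1$ for $i\in V(F)$, and that each pair $ij$ of vertices carries a symmetric kernel $g_{ij}$, with $|g_{ij}|\leq A$ if $ij\in E(F)$ and $|g_{ij}|\leq1$ otherwise. Then
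\[
\Bigl|\int\prod_if_i(x_i)\prod_{i<j}g_{ij}(x_i,x_j)\prod_id\omega(x_i)\Bigr|\leq C\bigl(\|g_e\|_{3;\omega,\omega}+\gamma^{1/3}\bigr).
\]
\end{proposition}

\begin{proof}
Denote the integral by $\Lambda$, and let $\pi_R^*$ be the restriction of $\pi_R$ to good tuples. For $y\notin R$ we have
\begin{equation}
\pi_{R\cup\{y\}}^*(\mathbf x,x_y)\leq\pi_R^*(\mathbf x)\,\omega_{N(y)\cap R}(x_y),\label{step}
\end{equation}
so each $\pi_R^*$ has total mass at most $C$. By (\ref{restr}), for any two sets $S',S''\subset R$,
\begin{equation}
(\omega_{S'},\omega_{S''})\text{ is }\gamma p^{\Delta-1-(|S'|+|S''|)/2}\text{-mixing}.\label{mix}
\end{equation}
For good tuples we may apply the results of Section \ref{sec2} with $M=\Delta+1$. We consider the two cases of Lemma \ref{lorder}.

\medskip
\emph{Case 1: all edges of a triangle $uvw$ have admissible orderings.} Let $e=uv$ and $R_0=V(F)\setminus\{u,v,w\}$. With $S$ and $T$ as above, put
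\[
\Phi(R)=\int\|g_{uv}\|_{3;\omega_{S\cap R},\omega_{T\cap R}}^3\,d\pi_R^*\qquad(R\subset R_0).
\]
Starting from $R=\varnothing$, add the vertices of $S\cup T$ in an admissible order, and then the other vertices of $R_0$. We claim that at each step
\[
\Phi(R\cup\{y\})\leq C(\Phi(R)+\gamma).
\]
In view of (\ref{step}), fix a good $\mathbf x\in V^R$ and set $\mu=\omega_{S\cap R}$, $\nu=\omega_{T\cap R}$, $\xi=\omega_{N(y)\cap R}$. If $y\in S\cap T$, then $s(y),t(y)\leq\Delta-3$. By (a) and (\ref{mix}), all three pairs are $\gamma p^2$-mixing, and the claim follows from Theorem \ref{thkey}. If $y\in S\setminus T$, then $(\xi,\mu)$ is $\gamma p^{3/2}$-mixing by (b), and $(\mu,\nu)$ is $1$-mixing, so Lemma \ref{lone}(i) applies. The case $y\in T\setminus S$ is symmetric. If $y\notin S\cup T$, we only use $\xi(V)\leq M$. Hence
\begin{equation}
\Phi(R_0)\leq C(\|g_{uv}\|_3^3+\gamma),\label{Phi}
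\end{equation}
and the analogous inequalities hold for $vw$ and $wu$.

By Lemma \ref{lhost}(ii), the tuples whose restriction to $R_0$ is not good contribute at most $C\gamma$ to $\Lambda$. Fix a good $\mathbf x\in V^{R_0}$. For $i\in\{u,v,w\}$, the factors in which $x_i$ is the only remaining variable combine with $\omega$ to give $\omega_{N(i)\cap R_0}$ times a function of modulus at most $1$. The integral over $x_u,x_v,x_w$ is therefore the trace of the product of the operators $g_{uv},g_{vw},g_{wu}$, taken with these weights and separated by diagonal contractions. By H\"older's inequality for Schatten norms, its modulus is at most the product of the three $3$-norms. Integrating against $\pi_{R_0}^*$, and using the ordinary H\"older inequality and (\ref{Phi}), we obtain
\[
|\Lambda|\leq C\gamma+C\prod_{e'\in\{uv,vw,wu\}}(\|g_{e'}\|_3^3+\gamma)^{1/3}.
\]
As $\gamma p^{\Delta-1}\leq p^2$ and $\sigma_1(g_{e'})\leq\sigma_1(A)\leq2$, Lemma \ref{lcut} gives $\|g_{e'}\|_3\leq C$. The required bound follows.

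\medskip
\emph{Case 2: an edge $e=uv$ lies in no triangle.} Let $R_0=V(F)\setminus\{u,v\}$. The sets $S=N(u)\setminus\{v\}$ and $T=N(v)\setminus\{u\}$ are disjoint and have size at most $\Delta-1$. As in Case 1,
\[
|\Lambda|\leq C\gamma+\int\|g_e\|_{\square;\omega_S,\omega_T}\,d\pi_{R_0}^*\leq C\gamma+C\Bigl(\int\|g_e\|_{\square;\omega_S,\omega_T}^2\,d\pi_{S\cup T}^*\Bigr)^{1/2}.
\]
If $S\cup T=\varnothing$ we are done, since $\|g_e\|_\square\leq\|g_e\|_3$. Otherwise list $S$ and then $T$, and let $z$ be the last vertex. For $y\in S$ we have $s(y)+k(y)\leq2s(y)\leq2\Delta-4$. For $y\in T$ we have $t(y)+k(y)\leq2\Delta-4$ if $y\neq z$, and $t(y)+k(y)\leq2\Delta-3$ if $y=z$. So, by (\ref{mix}), we may apply Lemma \ref{lone}(ii) with $\eta=\gamma p$ at each vertex other than $z$, and Lemma \ref{lone}(iii) at $z$. With $R=(S\cup T)\setminus\{z\}$ this yields
\[
\int\|g_e\|_{\square;\omega_S,\omega_T}^2\,d\pi_{S\cup T}^*\leq C\int\|g_e\|_{4;\omega_{S\cap R},\omega_{T\cap R}}^2\,d\pi_R^*\leq C(\|g_e\|_4^4+\gamma^2)^{1/2}.
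\]
Since $\|g_e\|_4\leq\|g_e\|_3$, the proof is complete.
\end{proof}

\subsection{From discrepancy to singular values}

Proposition \ref{pedge} assumes a bound on a singular value, whereas Theorem \ref{thmain} assumes only small discrepancy. By \cite{BN}, a direct conversion would cost a logarithmic factor. We avoid this by discarding a few vertices, following an idea of Alon, Coja-Oghlan, H\`an, Kang, R\"odl and Schacht \cite{ACHKRS}. We use Grothendieck's theorem in its factorization form (see \cite{Pis}): for every kernel $B$ and weight $\omega$ there are probability measures $\kappa,\kappa'$ on $V$ such that, for all $f,f'$,
\begin{equation}
\Bigl|\iint f(a)B_{ab}f'(b)\,d\omega\,d\omega\Bigr|\leq2\|B\|_\square\|f\|_{L^2(\kappa)}\|f'\|_{L^2(\kappa')}.\label{gro}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmain}]
Identify graphs with their adjacency matrices, let $\omega\equiv1/n$, and set
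\[
A=\tfrac12(1+\Gamma/p),\qquad g=\tfrac12(G/p-W).
\]
Then $0<A\leq1/p$, $G/p\leq2A$, $|g|\leq A$ and $\|g\|_\square\leq2\varepsilon$. Jumbledness gives (\ref{J}) with $\gamma=\varepsilon/2$ for indicator functions. Averaging over level sets and using the concavity of the square root, we get it for all $\phi,\psi:V\to[0,1]$. In particular, $\|B\|_\square\leq2\varepsilon p^{\Delta-1}$. Taking $X=Y$ to be a single vertex, we also see that $p\leq\beta$, so $1/n\leq\varepsilon$.

Let $V'$ be the set of vertices at which both $\kappa$ and $\kappa'$ in (\ref{gro}) are at most $1/(\sqrt\varepsilon\,n)$. Then $|V\setminus V'|\leq2\sqrt\varepsilon\,n$. Apply Lemma \ref{lhost}(i) to $H$ and to the events $x_i\notin V'$, and $x_i=x_j$ with $ij\notin E(H)$. It shows that at most $C\sqrt\varepsilon\,p^{e(H)}n^h$ homomorphisms from $H$ to $G$ either leave $V'$ or fail to be injective. Restricting the sum involving $W$ to $V'$ causes an error of the same order.

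For a spanning subgraph $F$ of $H$, define
\[
\Lambda(F)=n^{-h}\sum_{x_i\in X_i\cap V'}\ \prod_{ij\in E(F)}\frac{G(x_i,x_j)}p\prod_{ij\in E(H)\setminus E(F)}W(x_i,x_j).
\]
It suffices to show that $\Lambda(H)$ is within $C\varepsilon^{1/12}$ of the value of $\Lambda$ at the edgeless graph.

From now on we work on $V'$. By (\ref{gro}), there $(\omega,\omega)$ is $\gamma p^{\Delta-1}$-mixing with $\gamma=4\sqrt\varepsilon\leq1$. Since $\Delta\geq3$, Lemma \ref{lcut} gives
\[
\|g\|_3^3\leq C(\varepsilon^{1/3}+\gamma^{1/2})\leq C\varepsilon^{1/4}.
\]
Suppose that $F$ has an edge, and let $e$ be the edge given by Proposition \ref{pedge}. Then $2^{-e(F)}(\Lambda(F)-\Lambda(F-e))$ is an integral of the kind considered there, with $g$ on $e$, with $G/(2p)$ on the other edges of $F$, and with $W$ or $1$ on the remaining pairs. Therefore
\[
|\Lambda(F)-\Lambda(F-e)|\leq C\varepsilon^{1/12}.
\]
Deleting the edges of $H$ one at a time in this way proves the theorem.
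\end{proof}

\subsection{Tightness of the exponent}\label{sectight}

To show that the exponent cannot be lowered we do not need $K_t$-free graphs; graphs with too few copies of $K_t$ are enough, and classical ones will do.

Fix $t\geq3$ and let $q$ be an odd prime power. Take a nondegenerate quadratic form of elliptic type on $\mathbb F_q^{2t}$, so that its maximal totally singular subspaces have dimension $t-1$. The vertices of $\Gamma_q$ are the singular subspaces of dimension one, two of them being adjacent when they are orthogonal. We use the following standard facts (see \cite[Chapter 2]{BVM}). The graph $\Gamma_q$ is strongly regular, with order and degree
\[
n=\frac{(q^{t-1}-1)(q^t+1)}{q-1},\qquad d=\frac{q(q^{t-2}-1)(q^{t-1}+1)}{q-1}.
\]
Its other eigenvalues are $q^{t-2}-1$ and $-q^{t-1}-1$. The number of maximal totally singular subspaces is $\prod_{i=2}^t(q^i+1)$.

\begin{theorem}\label{thtight}
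Let $p=d/n$ and $q\to\infty$. Then $p\sim1/q$, and

\emph{(i)} $\Gamma_q$ is $(p,\beta)$-jumbled with $\beta=(1+o(1))p^{t-1}n$;

\emph{(ii)} $\Gamma_q$ has $O(p^{\binom t2+1}n^t)$ copies of $K_t$;

\emph{(iii)} at least $(\frac1{t-1}-o(1))e(\Gamma_q)$ edges must be deleted to make $\Gamma_q$ $K_t$-free.
\end{theorem}

\begin{proof}
We have $n\sim q^{2t-2}$ and $p\sim1/q$, so the second singular value is $q^{t-1}+1\sim p^{t-1}n$. This gives (i).

Every clique lies in a maximal totally singular subspace, and such a subspace contains $O(q^{t-2})$ vertices. Hence the number of copies of $K_t$ is
\[
O\bigl(q^{t(t+1)/2-1}\cdot q^{t(t-2)}\bigr)=O\bigl(q^{3\binom t2-1}\bigr),
\]
whereas $p^{\binom t2}n^t\sim q^{3\binom t2}$. This gives (ii).

Finally, the totally singular subspaces of dimension two partition the edges of $\Gamma_q$ into copies of $K_{q+1}$. Tur\'an's theorem applied to each of them gives (iii).
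\end{proof}

By (i), the constant $1$ is an $o(1)$-model of $\Gamma_q$. Thus both the counting lemma and the removal lemma for $K_t$ fail at $\beta=(1+o(1))p^{t-1}n$, already for $G=\Gamma_q$.

\section{Removal, stability and Ramsey theorems}\label{sec4}

We conclude with the consequences of Theorem \ref{thmain}. The deductions are the standard ones, as in \cite{CFZ}.

\begin{theorem}\label{thapp}
Let $\Delta\geq3$, let $H$ be a graph of order $h$ and maximum degree at most $\Delta$, and let $\varepsilon>0$ and $r\geq2$. There are $c,\delta>0$ such that every $(p,\beta)$-jumbled graph $\Gamma$ of order $n$ with $\beta\leq cp^\Delta n$ has the following properties.

\emph{(i)} Every subgraph of $\Gamma$ with at most $\delta p^{e(H)}n^h$ copies of $H$ can be made $H$-free by deleting at most $\varepsilon pn^2$ edges.

\emph{(ii)} If $\chi=\chi(H)\geq3$, then every $H$-free subgraph of $\Gamma$ with at least $(1-\frac1{\chi-1}-\delta)p\binom n2$ edges can be made $(\chi-1)$-partite by deleting at most $\varepsilon pn^2$ edges.

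\emph{(iii)} Every $r$-coloring of the edges of $\Gamma$ contains a monochromatic $H$.
\end{theorem}

\begin{proof}
We use the sparse regularity lemma of Kohayakawa and R\"odl \cite{Koh}, in the form given in \cite[Section 1.3]{CFZ}. For every $\zeta>0$ there is an integer $K$ such that the following holds if $c$ is small enough. Every spanning subgraph $G$ of $\Gamma$ has an equitable partition $V_1,\dots,V_k$ with $1/\zeta\leq k\leq K$ such that, for all but $\zeta k^2$ pairs $ij$, there is a number $w_{ij}$ with
\[
\bigl|e_G(X,Y)-pw_{ij}|X||Y|\bigr|\leq\zeta p|V_i||V_j|\quad\text{for all }X\subset V_i,\ Y\subset V_j.
\]
We choose $\zeta$ small in terms of $H,\Delta,\varepsilon,r$, and then $c$ and $\delta$ small in terms of $\zeta$ and $K$. Recall that $n\geq1/c$. Jumbledness gives $e_\Gamma(V_i,V_j)\leq(1+\zeta)p|V_i||V_j|$. So, at the cost of tripling the error, we may assume $0\leq w_{ij}\leq1$. Moreover, only $O(\zeta pn^2)$ edges lie inside classes or in exceptional pairs. In particular, $G$ has an $O(\zeta)$-model $W$.

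(i) Assume $\varepsilon<1$. Delete the edges inside classes, in exceptional pairs, and in pairs with $w_{ij}<\varepsilon$. At most $\varepsilon pn^2$ edges are lost. Suppose that a copy of $H$ survives. Let $X_i$ be the class containing its $i$th vertex, and let $n'\geq n/(2K)$ be the size of $X_1\cup\dots\cup X_h$. On this union $\Gamma$ is $(p,\zeta p^\Delta n')$-jumbled. The remaining graph has a $3\zeta$-model there, equal to $w_{ij}$ on the surviving pairs and to zero elsewhere. By Theorem \ref{thmain}, $H$ has at least
\[
\bigl(\varepsilon^{e(H)}(2h)^{-h}-C\zeta^{1/12}\bigr)p^{e(H)}(n')^h>h!\,\delta p^{e(H)}n^h
\]
embeddings in $G$, a contradiction.

(ii) By Theorem \ref{thmain}, the density of $H$ in $W$ is $O(\zeta^{1/12})$. Choosing edges independently with probabilities $W(x,y)$, we obtain a graph $G^*$ with $O(\zeta^{1/12}n^h)$ copies of $H$ such that
\[
|e_G(X,Y)-p\,e_{G^*}(X,Y)|=O(\zeta pn^2)\quad\text{for all }X,Y.
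\]
The removal lemma for dense graphs and the Erd\H{o}s--Simonovits stability theorem \cite{Sim} give a partition into $\chi-1$ classes that together span at most $\varepsilon n^2/2$ edges of $G^*$. These classes span at most $\varepsilon pn^2$ edges of $G$.

(iii) Let $W_1,\dots,W_r$ be $O(\zeta)$-models of the color classes, and let $m$ be the $r$-color Ramsey number of $H$. The kernel $\sum_iW_i$ is bounded by $r$, and $\|\sum_iW_i-1\|_\square=O(r\zeta)$. Replacing this kernel by $1$ on one edge at a time, we see that the density of $K_m$ in it is at least $1/2$. Expand this density as a sum over the $r$-colorings of $K_m$. Each coloring contains a monochromatic $H$, so $H$ has density at least $r^{-\binom m2}/2$ in some $W_i$. By Theorem \ref{thmain}, the $i$th color class contains $H$.
\end{proof}

Theorems \ref{thmain}, \ref{thtight} and \ref{thapp}(i) together solve Problem \ref{prob} for all $t\geq4$. For $H=K_4$, the graphs of Han, Ihringer and Van Maldeghem \cite{HIV} show that the exponent in parts (ii) and (iii) of Theorem \ref{thapp} is also optimal. We do not know whether it is optimal in these two parts for larger cliques.

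\begin{thebibliography}{99}

\bibitem{ABSS} P. Allen, J. B\"ottcher, J. Skokan and M. Stein, Regularity inheritance in pseudorandom graphs, \emph{Random Structures Algorithms} 56 (2020), 306--338.

\bibitem{Alon} N. Alon, Explicit Ramsey graphs and orthonormal labelings, \emph{Electron. J. Combin.} 1 (1994), R12.

\bibitem{ACHKRS} N. Alon, A. Coja-Oghlan, H. H\`an, M. Kang, V. R\"odl and M. Schacht, Quasi-randomness and algorithmic regularity for graphs with general degree distributions, \emph{SIAM J. Comput.} 39 (2010), 2336--2362.

\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006), 495--519.

\bibitem{BIP} A. Bishnoi, F. Ihringer and V. Pepe, A construction for clique-free pseudorandom graphs, \emph{Combinatorica} 40 (2020), 307--314.

\bibitem{BN} B. Bollob\'as and V. Nikiforov, Graphs and Hermitian matrices: discrepancy and singular values, arXiv preprint, April 2004.

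\bibitem{BVM} A. E. Brouwer and H. Van Maldeghem, \emph{Strongly Regular Graphs}, Cambridge University Press, 2022.

\bibitem{CG} F. Chung and R. Graham, Sparse quasi-random graphs, \emph{Combinatorica} 22 (2002), 217--244.

\bibitem{CGW} F. Chung, R. Graham and R. Wilson, Quasi-random graphs, \emph{Combinatorica} 9 (1989), 345--362.

\bibitem{Con} D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, Extremal results in sparse pseudorandom graphs, \emph{Adv. Math.} 256 (2014), 206--290.

\bibitem{HIV} J. Han, F. Ihringer and H. Van Maldeghem, Optimally pseudorandom $K_4$-free graphs, arXiv:2609.32461.

\bibitem{Koh} Y. Kohayakawa, Szemer\'edi's regularity lemma for sparse graphs, in \emph{Foundations of Computational Mathematics}, Springer, 1997, 216--230.

\bibitem{KRSS} Y. Kohayakawa, V. R\"odl, M. Schacht and J. Skokan, On the triangle removal lemma for subgraphs of sparse pseudorandom graphs, in \emph{An Irregular Mind}, Springer, 2010, 359--404.

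\bibitem{KS} M. Krivelevich and B. Sudakov, Pseudo-random graphs, in \emph{More Sets, Graphs and Numbers}, Springer, 2006, 199--262.

\bibitem{Pis} G. Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} 49 (2012), 237--323.

\bibitem{Sim} M. Simonovits, A method for solving extremal problems in graph theory, stability problems, in \emph{Theory of Graphs (Tihany, 1966)}, Academic Press, 1968, 279--319.

\bibitem{SSV} B. Sudakov, T. Szab\'o and V. H. Vu, A generalization of Tur\'an's theorem, \emph{J. Graph Theory} 49 (2005), 187--195.

\bibitem{Tho} A. Thomason, Pseudo-random graphs, in \emph{Random Graphs '85}, North-Holland, 1987, 307--331.

\bibitem{Tom} P. A. Tomas, A restriction theorem for the Fourier transform, \emph{Bull. Amer. Math. Soc.} 81 (1975), 477--478.

\end{thebibliography}

\end{document}
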